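# Lindelöf function spaces with non-Lindelöf squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct in ZFC a separable σ-compact space $X$ such that $C_p(X)$ is Lindelöf and $C_p(X)\times C_p(X)$ is not even normal. This solves a problem of Arhangel'skii. The first non-Lindelöf power of $C_p(X)$ can be any prescribed $d$ with $2\le d\le\omega$. Under the Continuum Hypothesis we construct a compact space $K$ such that the Banach space $C(K)$ is hereditarily Lindelöf in its weak topology, while its square is not Lindelöf in either the weak or the pointwise topology. This gives consistent negative answers to problems of Corson and Velichko.

## 1. Introduction

Spaces are Tychonoff and Banach spaces are real. $C_p(X)$ is the space of continuous real functions on $X$ with the topology of pointwise convergence. A Banach space is *weakly Lindelöf* if it is Lindelöf in its weak topology. We consider four long-standing problems.

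1. (Arhangel'skii [2, 3].) If $C_p(X)$ is Lindelöf, is $C_p(X)\times C_p(X)$ Lindelöf? What if $X$ is compact?
2. (Arhangel'skii; see [10, Question 5.2].) Is $C_p(X)\times C_p(X)$ always a continuous image of $C_p(X)$?
3. (Going back to Corson [7].) Is the square of a weakly Lindelöf Banach space weakly Lindelöf?
4. (Velichko and Arhangel'skii [2, Problems 18 and 19].) If $C_p(X)$ is hereditarily Lindelöf, or has countable spread, is the same true of its finite powers?

Problem 4 is raised again in Reznichenko's recent paper [15, §9], which was our starting point. The form considered there is whether all finite powers of a separable compact space $K$ are hereditarily separable when $C_p(K)$ is hereditarily Lindelöf.

### Previous results

Okunev [11] answered Problem 1 positively for strongly zero-dimensional $X$. In the other direction, Okunev and Tamano [12] found in ZFC two separable σ-compact spaces $X,Y$ for which $C_p(X)^\omega$ and $C_p(Y)^\omega$ are Lindelöf but $C_p(X)\times C_p(Y)$ is not. Peng and Wu [13] constructed a Lindelöf topological group with non-Lindelöf square.

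For Problem 2, Gul'ko and Marciszewski found spaces $C_p(X)$ not homeomorphic to their squares. Krupski and Marciszewski found such an example with $X$ metrizable; see [10].

For Problem 3, Pol [14] proved that Corson's property (C), the convex analogue of the Lindelöf property, is preserved by finite products.

Arhangel'skii answered Problem 4 positively for zero-dimensional $X$ [1], and for all $X$ if there are no $S$-spaces [4]. The latter assumption is consistent by a theorem of Todorčević [16].

To our knowledge, no counterexample to any of the four problems was known, even consistently.

### New results

**Theorem A (ZFC).** *Let $2\le d\le\omega$. There is a separable σ-compact space $X$ such that $C_p(X)^k$ is Lindelöf whenever $1\le k<d$, while $C_p(X)^d$ contains a closed discrete set of size $\mathfrak c$ and is not normal.*

The case $d=2$ answers the main question of Problem 1 negatively. It also answers Problem 2 negatively, since continuous images of Lindelöf spaces are Lindelöf. The case $d=\omega$ shows that all finite powers of $C_p(X)$ can be Lindelöf when the countable power is not.

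**Theorem B (CH).** *There is a first countable, hereditarily separable, connected compact space $K$ such that:*

1. *$C(K)$ is hereditarily Lindelöf in the weak topology, and hence so is $C_p(K)$;*
2. *$C(K)\times C(K)$ has an uncountable subset that is closed and discrete in both the pointwise and the weak topology;*
3. *$K^3$ has an uncountable discrete subspace.*

Thus under CH the compact case of Problem 1, Problem 3, and all the forms of Problem 4 above have negative answers. Together with [4, 16], this shows that Problem 4 is independent of ZFC.

Under $\mathrm{MA}(\omega_1)$, every separable compact $K$ with Lindelöf $C_p(K)$ is metrizable (Reznichenko; see [15]). So Theorem B cannot be proved in ZFC, and neither can Theorem A with "compact" in place of "σ-compact". We do not decide whether ZFC alone gives a counterexample to Problem 3, or a nonseparable compact counterexample to Problem 1.

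### Methods and quoted results

Both proofs use dimension to distinguish real-valued from vector-valued functions. Theorem A combines the Borsuk–Ulam theorem with a Bernstein-type diagonalization in the spirit of [12]. Theorem B uses the fact that a real function on a circle takes all its values on a semicircle, whereas a circle map of degree one is onto. Its construction resolves points as in Fedorchuk [8], with CH bookkeeping as for the Kunen line [9]. A related method of splitting points appears in [6].

We use two theorems from $C_p$-theory.

* **Baturov's theorem** ([5]; [3, Theorem III.6.1]). If $X$ is a Lindelöf Σ-space, for instance a σ-compact space, and $C_p(X)$ has no uncountable closed discrete subset, then $C_p(X)$ is Lindelöf.
* **Reznichenko's theorem** ([3, §I.5]). A normal $C_p(X)$ has no uncountable closed discrete subset. This is used only for the non-normality in Theorem A.

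Both apply to $C_p(X)^k=C_p(X\times k)$ for $1\le k\le\omega$.

Recall that a set is closed and discrete exactly when it has no accumulation point. Every accumulation point of a set is a limit along a nonprincipal ultrafilter on that set.

## 2. Proof of Theorem A

Let $P=2^\omega$ and $Y=[-1,1]^d$, each with a fixed compatible metric. For $1\le k<d$, regard the sphere $S^k$ as a subset of $Y$, using the first $k+1$ coordinates.

We work in the product space $Y^P$. Let $Z_n\subset Y^P$ consist of the maps $P\to Y$ that depend only on the first $n$ digits, and put $Z=\bigcup_n Z_n$. Thus $Z$ is the set of locally constant maps. Each $Z_n$ is compact, and its topology is induced by the uniform metric. The space $Z$ is separable and dense in $Y^P$.

For $p\in P$, let $\tau_p$ be the involution of $Y^P$ that changes the sign at $p$:

$$(\tau_px)(p)=-x(p),\qquad (\tau_px)(q)=x(q)\quad(q\ne p).$$

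### 2.1. A Borsuk–Ulam lemma

**Lemma 2.1.** *Let $1\le k<d$ and $q\in P$, and let $f:Z\cup\tau_qZ\to\mathbb R^k$ be continuous. Then there is $z\in Z$ with $z(q)\neq0$ and $f(z)=f(\tau_qz)$.*

*Proof.* Suppose not. Put $\Omega=(S^k)^P$, $Z'=Z\cap\Omega$ and $D=Z'\cup\tau_qZ'$. The set $D$ is dense in $\Omega$. The map $g=f-f\circ\tau_q$ has no zero on $D$, and $g\circ\tau_q=-g$.

For $1\le j\le k$, choose an open set $O_j\subset\Omega$ with $O_j\cap D=\{x\in D:g_j(x)>0\}$. By density, $O_j\cap\tau_qO_j=\varnothing$. The open set

$$O=\bigcup_{j=1}^k(O_j\cup\tau_qO_j)$$

is $\tau_q$-invariant and contains $Z'$. We shall construct a continuous $\gamma:S^k\to O$ with $\gamma(-y)=\tau_q\gamma(y)$.

Let $e_0,\dots,e_k$ be the standard basis of $\mathbb R^{k+1}$. For $0\le i\le k$ and $y\in S^k$, let $s_i(y)\in S^k$ be the normalization of

$$y_i\,y+\max\Big\{0,\frac1{k+1}-y_i^2\Big\}e_i.$$

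This vector is nonzero, since its $i$-th coordinate is at least $1/(k+1)$. The maps $s_i$ are continuous and even. Every $y$ has a coordinate with $y_i^2\ge1/(k+1)$, and for that $i$ we have $s_i(y)=\pm y$.

We define continuous even maps $z_i:S^k\to Z'$ with $z_i(y)(q)=s_i(y)$, and finite sets $F_i\subset P$, for $0\le i\le k$. Let $z_0(y)$ be the constant map with value $s_0(y)$.

Given $z_i$, cover the compact set $z_i(S^k)$ by finitely many basic open subsets of $\Omega$ contained in $O$. Let $F_i$ be the set of coordinates they involve. Then

$$\text{every }x\in\Omega\text{ that agrees on }F_i\text{ with some }z_i(y)\text{ belongs to }O.\tag{1}$$

If $i<k$, choose a clopen neighbourhood $V$ of $q$ disjoint from $(F_0\cup\dots\cup F_i)\setminus\{q\}$. Let $z_{i+1}(y)$ equal $s_{i+1}(y)$ on $V$ and $z_i(y)$ off $V$.

Now let $\gamma(y)$ equal $y$ at $q$ and $z_k(y)$ elsewhere. Then $\gamma$ is continuous and $\gamma(-y)=\tau_q\gamma(y)$. Given $y$, choose $i$ with $s_i(y)=\pm y$. One of $\gamma(y)$ and $\tau_q\gamma(y)$ agrees with $z_i(y)$ on $F_i$. By (1) and the invariance of $O$, we get $\gamma(y)\in O$.

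The open sets $A_j=\gamma^{-1}(O_j)$ satisfy $A_j\cap(-A_j)=\varnothing$, and the sets $\pm A_j$ cover $S^k$. Therefore

$$y\mapsto\big(\operatorname{dist}(y,S^k\setminus A_j)-\operatorname{dist}(-y,S^k\setminus A_j)\big)_{j=1}^k$$

is a continuous odd map $S^k\to\mathbb R^k$ without zeros. This contradicts the Borsuk–Ulam theorem. ∎

### 2.2. The space

A *task* consists of clopen sets $B_i\subset2^\omega$ for $i\in\omega$, possibly empty, together with continuous maps

$$B_i\ni b\mapsto p_i^b\in P,\qquad B_i\ni b\mapsto w_i^b\in Z,$$

such that:

* each map $b\mapsto p_i^b$ is finite-to-one;
* $p_i^b\ne p_j^b$ whenever $i\ne j$ and $b\in B_i\cap B_j$;
* $w_i^b(p_i^b)\ne0$ for all $b\in B_i$.

**Lemma 2.2.** *There are a set $C\subset P$ of size $\mathfrak c$ and points $z_p\in Z$ with $z_p(p)\ne0$, for $p\in P\setminus C$, with the following property. For every task there is $b\in2^\omega$ such that*

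$$p_i^b\notin C\quad\text{and}\quad z_{p_i^b}=w_i^b\qquad\text{for all }i\text{ with }b\in B_i.$$

*Proof.* Since $|Z|=\mathfrak c$ and each $B_i$ is separable, there are at most $\mathfrak c$ tasks. List them in order type $\mathfrak c$ and treat them recursively, using countably many points of $P$ at each step.

At a given step, fewer than $\mathfrak c$ points have been used. Each of them has the form $p_i^b$ for only countably many $b$. So we can choose $b$ such that all the points $p_i^b$ with $b\in B_i$ are unused. Declare these points to be outside $C$ and set $z_{p_i^b}=w_i^b$. Then put one further unused point into $C$.

At the end, declare each unused $p$ to be outside $C$, and let $z_p$ be a nonzero constant map. ∎

Fix such $C$ and $(z_p)$, and define

$$T_n=Z_n\cup\{\tau_qz:q\in C,\ z\in Z_n\}\cup\{\tau_pz_p:p\notin C,\ z_p\in Z_n\},\qquad T=\bigcup_nT_n.$$

The sets $T_n$ increase, and each is compact. To see this, consider a net of points $\tau_{p_\nu}z_\nu$ from the second or third set. After passing to a subnet, $z_\nu\to z\in Z_n$, and either $p_\nu$ is a constant $p$, or $p_\nu$ eventually differs from each given point of $P$. In the first case the net converges to $\tau_pz\in T_n$; if $p\notin C$, it is constant. In the second case it converges to $z$.

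So $T$ is σ-compact. It is separable because $Z$ is dense in it.

For $1\le k\le\omega$, let

$$\mathcal A_k=\{f\in C(T,\mathbb R^k): f(\tau_pz_p)=f(z_p)\text{ for all }p\in P\setminus C\},$$

with the topology of pointwise convergence. Define $\Delta:T\to\mathbb R^{\mathcal A_1}$ by $\Delta(x)=(f(x))_{f\in\mathcal A_1}$, and put

$$X=\Delta(T).$$

This is a separable σ-compact Tychonoff space. Since $\Delta$ is a continuous surjection onto $X$, the map $g\mapsto g\circ\Delta$ embeds $C_p(X)$ in $C_p(T)$. Its range lies in $\mathcal A_1$ because $\Delta(\tau_pz_p)=\Delta(z_p)$. The coordinate functions on $X$ show that its range is all of $\mathcal A_1$. Hence

$$C_p(X)^k\cong\mathcal A_k\qquad(1\le k\le\omega).$$

### 2.3. The $d$-th power

**Proposition 2.3.** *$\mathcal A_d$ has a closed discrete subset of size $\mathfrak c$.*

*Proof.* For $q\in C$, define $E_q(x)=x(q)$. These are distinct members of $\mathcal A_d$. Suppose that $g\in\mathcal A_d$ is their limit along a nonprincipal ultrafilter $\mathcal U$ on $C$, and let $p$ be the limit of $\mathcal U$ in $P$.

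Every $z\in Z$ is continuous on $P$, so $g(z)=z(p)$. By density, $g(x)=x(p)$ for all $x\in T$.

Whether or not $p\in C$, there is $z\in Z$ with $z(p)\ne0$ and $\tau_pz\in T$. Since $\mathcal U$ is nonprincipal,

$$-z(p)=g(\tau_pz)=\lim_{q\to\mathcal U}(\tau_pz)(q)=\lim_{q\to\mathcal U}z(q)=z(p).$$

This is a contradiction. ∎

### 2.4. The smaller powers

**Proposition 2.4.** *If $1\le k<d$, then every uncountable $\mathcal F\subset\mathcal A_k$ contains a sequence of distinct functions that converges in $\mathcal A_k$.*

*Proof.* Let $Q=Y^\omega$. Fix a countable base $\mathcal B$ of $Q$ closed under finite unions, and a countable uniformly dense set $\mathcal H\subset C(Q,\mathbb R^k)$.

**Step 1: coding a function.** We assign to each $f\in\mathcal A_k$ a *code*. It consists of distinct points $p_i\in P$, points $w_i\in Z$ and integers $r_i\ge1$ for $i\in\omega$, and triples $(V_n,U_n,h_n)\in\mathcal B\times\mathcal B\times\mathcal H$ for $n\in\omega$. Writing $\pi(x)=(x(p_i))_{i\in\omega}\in Q$, we require:

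* **(C1)** $\pi(T_n)\subset V_n\subset\overline{V_n}\subset U_n$.
* **(C2)** $\|f(x)-h_n(\pi(x))\|\le2^{-n}$ whenever $x\in T$ and $\pi(x)\in U_n$.
* **(C3)** $w_i\in Z_{r_i}$, $\ \tau_{p_i}w_i\in T_{r_i}$, and $f(\tau_{p_i}w_i)=f(w_i)$.
* **(C4)** $\operatorname{dist}(w_i(p_i),0)\ge1/r_i$, and $\operatorname{dist}(p_i,p_j)\ge1/r_i$ for $j<i$.

To obtain a code, cover each $T_n$ by finitely many basic open subsets of $Y^P$, each meeting $T$ in a nonempty set on which $f$ oscillates by less than $2^{-n-1}$. Choose distinct points $p_i$ that include all coordinates involved in all these covers.

The $n$-th cover then consists of sets $\pi^{-1}(G_j)$ with $G_j$ open in $Q$. By compactness, choose $V_n,U_n\in\mathcal B$ satisfying (C1), with $\overline{U_n}\subset\bigcup_jG_j$. Take continuous $\varphi_j:Q\to[0,1]$ vanishing off $G_j$, with $\sum_j\varphi_j=1$ on $\overline{U_n}$. Pick $c_j\in f(T\cap\pi^{-1}(G_j))$. Any $h_n\in\mathcal H$ within $2^{-n-1}$ of $\sum_j\varphi_jc_j$ satisfies (C2).

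If $p_i\notin C$, take $w_i=z_{p_i}$. If $p_i\in C$, take $w_i$ from Lemma 2.1. Then (C3) and (C4) hold for all sufficiently large $r_i$.

We mark the entries of the code of $f$ with a superscript $f$.

**Step 2: building a task.** We construct uncountable sets $\mathcal F_s\subset\mathcal F$ for $s\in2^{<\omega}$, with $\mathcal F_{s0}$ and $\mathcal F_{s1}$ disjoint subsets of $\mathcal F_s$. For $|s|=n+1$ we require:

* **(S1)** $(V_n^f,U_n^f,h_n^f,r_n^f)$ is constant on $\mathcal F_s$.
* **(S2)** For $i\le n$, the sets $\{p_i^f:f\in\mathcal F_s\}$ and $\{w_i^f:f\in\mathcal F_s\}$ have diameter at most $2^{-n}$, the latter in the uniform metric.
* **(S3)** The map $f\mapsto p_n^f$ is constant or injective on $\mathcal F_s$.

For every $s$ we also require:

* **(S4)** If $i<|s|$ and $f\mapsto p_i^f$ is injective on $\mathcal F_s$, then the images of $\mathcal F_{s0}$ and $\mathcal F_{s1}$ under this map have disjoint closures.

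Start with $\mathcal F_\varnothing=\mathcal F$. Given $\mathcal F_s$, consider on it the map $f\mapsto(p_i^f)_{i<|s|}$. For all but countably many $f\in\mathcal F_s$, every neighbourhood of the image of $f$ has uncountable preimage. Take two distinct such functions. Their images differ in every coordinate that is injective on $\mathcal F_s$. Inside the preimages of small neighbourhoods of these two images, choose disjoint uncountable sets. They satisfy (S4). Shrinking each of them by the pigeonhole principle gives (S1)–(S3).

For $b\in2^\omega$, let $(V_n^b,U_n^b,h_n^b,r_n^b)$ be the constant value in (S1) on $\mathcal F_{b|(n+1)}$. For any choice of $f_n\in\mathcal F_{b|(n+1)}$, the limits

$$p_i^b=\lim_n p_i^{f_n}\in P,\qquad w_i^b=\lim_n w_i^{f_n}\in Z_{r_i^b}$$

exist by (S2), the second one uniformly on $P$. They do not depend on the choice of the $f_n$, and they are continuous in $b$. Condition (C4) passes to the limit. Hence the points $p_i^b$, $i\in\omega$, are distinct, and $w_i^b(p_i^b)\ne0$.

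Let $B_i$ be the clopen set of those $b$ for which $f\mapsto p_i^f$ is injective on $\mathcal F_{b|(i+1)}$. By (S4), the map $b\mapsto p_i^b$ is injective on each cylinder of length $i+1$ contained in $B_i$. So it is finite-to-one on $B_i$, and we have defined a task.

**Step 3: constructing the limit.** Fix $b$ as given by Lemma 2.2 for this task, and omit the superscript $b$ from now on. Put $\pi(x)=(x(p_i))_i$. Choose distinct functions $f_n\in\mathcal F_{b|(n+1)}$, and write $p_i^n,w_i^n,\pi_n$ for the objects in the code of $f_n$. For $n\ge m$, the $m$-th triple in that code is $(V_m,U_m,h_m)$.

Call $i$ *moving* if $b\in B_i$. If $i$ is moving, then $p_i\notin C$ and $z_{p_i}=w_i$. If $i$ is not moving, then $p_i^n=p_i$ for all $n\ge i$. Call the points $\tau_{p_i}w_i\in T$ with $i$ moving *exceptional*.

Say that a sequence $(x_n)$ in $T$ *represents* $x\in T$ if $\pi_n(x_n)\to\pi(x)$ in $Q$. We make two observations.

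(a) *A nonexceptional $x\in T$ is represented by the constant sequence $x_n=x$.* By the definition of $T$, such an $x$, as a function on $P$, is continuous at $p_i$ for every moving $i$. Hence $x(p_i^n)\to x(p_i)$ for all $i$.

(b) *If $i$ is moving, then $(w_i^n)_n$ represents $w_i$, and $(\tau_{p_i^n}w_i^n)_n$ represents $\tau_{p_i}w_i$.* The first assertion follows from the uniform convergence $w_i^n\to w_i$ and the continuity of $w_i$. The second follows by changing the sign of the $i$-th coordinate in $Q$, since the sequences $(p_j^n)_j$ and $(p_j)_j$ are injective.

By (a), (b) and (C3), every $x\in T$ has a representing sequence that eventually lies in a single $T_N$. For each $m\ge N$, condition (C1) gives $\pi_n(x_n)\in V_m$ for large $n$. Hence

$$\pi(x)\in\overline{V_m}\subset U_m\quad\text{for all sufficiently large }m.\tag{2}$$

Now let $(x_n)$ be any sequence representing $x$, and let $m$ be any index with $\pi(x)\in U_m$. Then $\pi_n(x_n)\in U_m$ for large $n$, so (C2) gives

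$$\limsup_n\|f_n(x_n)-h_m(\pi(x))\|\le2^{-m}.\tag{3}$$

By (2) and (3), the sequences $(f_n(x_n))_n$ and $(h_m(\pi(x)))_m$ converge to a common limit. Call it $g(x)$. In particular,

$$f_n(x_n)\to g(x)\quad\text{whenever }(x_n)\text{ represents }x.\tag{4}$$

By (3), $\|g-h_m\circ\pi\|\le2^{-m}$ on the relatively open set $T\cap\pi^{-1}(U_m)$. By (2), each point of $T$ lies in these sets for all large $m$. Therefore $g$ is continuous.

We check that $g\in\mathcal A_k$. Let $p\notin C$. If $p$ is not $p_i$ for any moving $i$, then (a) and (4) give

$$g(\tau_pz_p)=\lim_nf_n(\tau_pz_p)=\lim_nf_n(z_p)=g(z_p).$$

If $p=p_i$ with $i$ moving, then $z_p=w_i$, and (b), (4) and (C3) give

$$g(\tau_{p_i}w_i)=\lim_nf_n(\tau_{p_i^n}w_i^n)=\lim_nf_n(w_i^n)=g(w_i).$$

Finally, $f_n\to g$ at all nonexceptional points, by (a) and (4). Every member of $\mathcal A_k$ takes the same value at an exceptional point $\tau_{p_i}w_i$ as at the nonexceptional point $w_i=z_{p_i}$. So $f_n\to g$ on all of $T$. ∎

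Proposition 2.4 and Baturov's theorem show that $C_p(X)^k$ is Lindelöf for $1\le k<d$. Proposition 2.3 and Reznichenko's theorem give the assertions about $C_p(X)^d$. This proves Theorem A.

## 3. Proof of Theorem B

Assume CH. Let $\mathbb D\subset\mathbb C$ be the closed unit disc and $\mathbb T$ the unit circle. For a compact space $L$, let $M(L)$ be the set of positive Radon measures on $L$ of mass at most $1$, with the weak\* topology. It is compact, and it is metrizable if $L$ is. Spaces of maps $C(\mathbb T,L)$ carry the topology of uniform convergence.

A *fold* is a continuous map $\rho:\mathbb T\to\mathbb T$ whose range lies in a closed semicircle. Equivalently, $\rho=ce^{\mathrm i\psi}$ with $c\in\mathbb T$ and $\psi:\mathbb T\to[-\pi/2,\pi/2]$ continuous. Fix a countable dense subset $\mathcal R$ of the set of folds.

**Lemma 3.1.** *Let $h:\mathbb T\to\mathbb R$ be continuous, let $\nu$ be a finite positive Borel measure on $\mathbb T$, and let $\varepsilon>0$. There is a fold $\rho$ with $\int|h\circ\rho-h|\,d\nu<\varepsilon$.*

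*Proof.* Choose a closed semicircle $A$ containing a minimum point and a maximum point of $h$. Then $h(A)=h(\mathbb T)$.

Choose finitely many disjoint closed arcs $I_r$ on which $h$ has small oscillation and whose complement has small $\nu$-measure. They can be obtained from a fine partition with $\nu$-null endpoints by shrinking its arcs slightly. Pick $a_r\in A$ with $h(a_r)\in h(I_r)$. Let $\rho=a_r$ on $I_r$, and extend $\rho$ continuously across the gaps with values in $A$. If the oscillations and the measure of the gaps are small enough, then $\rho$ is as required. ∎

### 3.1. The construction

Fix distinct points $b_\alpha$, $\alpha<\omega_1$, in the interior of $\mathbb D$. We construct compact spaces $K_\gamma\subset\mathbb D\times\mathbb T^\gamma$ for $\gamma\le\omega_1$, each projecting onto all the earlier ones. We write $\mathrm{pr}_\beta$ for the projection onto $K_\beta$ from any later stage. A *fibre* always means a fibre of $\mathrm{pr}_0$.

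Let $K_0=\mathbb D$, and take inverse limits at limit stages. At stage $\beta<\omega_1$ there will be a unique point $x_\beta\in K_\beta$ over $b_\beta$. We shall choose a continuous map $u_\beta:K_\beta\setminus\{x_\beta\}\to\mathbb T$ and set

$$K_{\beta+1}=\operatorname{graph}(u_\beta)\cup(\{x_\beta\}\times\mathbb T).$$

This set is closed in $K_\beta\times\mathbb T$. The spaces $K_\gamma$ with $\gamma<\omega_1$ are metrizable.

By induction, every fibre of $K_\gamma$ is a singleton, except for the fibres over $b_\alpha$ with $\alpha<\gamma$. The $\alpha$-th circle coordinate maps such a fibre homeomorphically onto $\mathbb T$. Let $j_\alpha^\gamma:\mathbb T\to K_\gamma$ be the inverse of this homeomorphism. For $\alpha\ge\gamma$, let $j_\alpha^\gamma$ be the constant map to the point over $b_\alpha$. Then $\mathrm{pr}_\beta\circ j_\alpha^\gamma=j_\alpha^\beta$ for $\beta\le\gamma$, and

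$$j_\alpha^{\beta+1}=(j_\alpha^\beta,\ u_\beta\circ j_\alpha^\beta)\quad(\alpha\ne\beta),\qquad j_\beta^{\beta+1}(y)=(x_\beta,y).\tag{5}$$

Let $H$ be the Hilbert cube. For $k\ge1$ and $s=(t,\alpha_1,\dots,\alpha_k)\in H\times\omega_1^k$, write $\alpha_i(s)=\alpha_i$ and

$$J_\gamma(s)=(t,j_{\alpha_1}^\gamma,\dots,j_{\alpha_k}^\gamma)\in E_\gamma^k:=H\times C(\mathbb T,K_\gamma)^k.$$

For $\gamma<\omega_1$, the space $E_\gamma^k$ is separable and metrizable. Fix a countable base for it as soon as $K_\gamma$ is defined.

A *pattern* is a nonempty countable subset of $H\times\omega_1^k$, for some $k\ge1$. By CH, list all patterns as $(S_\nu)_{\nu<\omega_1}$. A pattern $S$ is *active at $\beta$* if $S=S_\nu$ for some $\nu\le\beta$ and all ordinals occurring in $S$ are less than $\beta$. Each pattern is active from some stage on.

A *requirement at $\beta$* is a quadruple $(S,i,U,\rho)$ such that:

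* $S\subset H\times\omega_1^k$ is active at $\beta$, and $1\le i\le k$;
* $U$ belongs to the fixed base of $E_\beta^k$, and $\rho\in\mathcal R$;
* $b_\beta$ lies in the closure of $\{b_{\alpha_i(s)}:s\in S,\ J_\beta(s)\in U\}$.

We choose $u_\beta$ with the following two properties.

* **(R1)** $u_\beta$ maps each fibre other than $\{x_\beta\}$ into a closed semicircle, and $u_\beta=\mathrm{pr}_0$ over $\partial\mathbb D$.
* **(R2)** For each requirement $(S,i,U,\rho)$ at $\beta$, there is $s\in S$ with $J_\beta(s)\in U$ and $u_\beta\circ j^\beta_{\alpha_i(s)}=\rho$.

To do so, list the at most countably many requirements as $(S^n,i_n,U_n,\rho_n)$. Choose $s_n\in S^n$ with $J_\beta(s_n)\in U_n$ so that, for $a_n=\alpha_{i_n}(s_n)$, the positive numbers $|b_{a_n}-b_\beta|$ strictly decrease and are less than $2^{-n}$. The points $b_{a_n}$ are distinct, and they form a closed discrete subset of $\mathbb D\setminus\{b_\beta\}$ disjoint from $\partial\mathbb D$. Write $\rho_n=c_ne^{\mathrm i\psi_n}$ as in the definition of a fold.

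There is a continuous $\Phi:\mathbb D\setminus\{b_\beta\}\to\mathbb T$ that is the identity on $\partial\mathbb D$ and satisfies $\Phi(b_{a_n})=c_n$. To get it, multiply the radial retraction from $b_\beta$ by $e^{\mathrm i\theta}$. Here the real function $\theta$, given by Tietze's theorem, vanishes on $\partial\mathbb D$ and takes suitable values at the points $b_{a_n}$.

By Tietze's theorem again, there is a continuous $\Psi:K_\beta\setminus\{x_\beta\}\to[-\pi/2,\pi/2]$ that vanishes over $\partial\mathbb D$ and satisfies $\Psi\circ j^\beta_{a_n}=\psi_n$. Then

$$u_\beta=(\Phi\circ\mathrm{pr}_0)\,e^{\mathrm i\Psi}$$

satisfies (R1) and (R2). This completes the construction.

Put $K=K_{\omega_1}$, $j_\alpha=j_\alpha^{\omega_1}$ and $\Gamma_\alpha=j_\alpha(\mathbb T)$. Let $F_\beta:K\to\mathbb T$ be the $\beta$-th circle coordinate. Then $F_\beta\circ j_\beta$ is the identity. By (R1), $F_\beta$ maps every fibre other than $\Gamma_\beta$ into a closed semicircle, and $F_\beta=\mathrm{pr}_0$ over $\partial\mathbb D$. In particular, the functions $F_\beta$ are distinct.

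### 3.2. The square

**Proposition 3.2.** *The set $\{F_\beta:\beta<\omega_1\}$ is closed and discrete in $C_p(K,\mathbb C)=C_p(K)^2$.*

*Proof.* Suppose that a continuous $G$ is the pointwise limit of the $F_\beta$ along a nonprincipal ultrafilter. Then $G$ takes values in $\mathbb T$ and equals $\mathrm{pr}_0$ over $\partial\mathbb D$. On a given fibre, all but at most one of the $F_\beta$ take values in closed semicircles. Taking the limit of the midpoints of these semicircles, we see that $G$ maps this fibre into a closed semicircle too.

Since $\mathrm{pr}_0$ is a closed map, there is a finite open cover $(V_r)$ of $\mathbb D$ such that $G$ omits a value of $\mathbb T$ on each $\mathrm{pr}_0^{-1}(V_r)$. On that set write $G=e^{\mathrm i\theta_r}$ with $\theta_r$ real and continuous. Let $(\lambda_r)$ be a partition of unity with $\operatorname{supp}\lambda_r\subset V_r$, and put

$$\theta=\sum_r(\lambda_r\circ\mathrm{pr}_0)\,\theta_r\in C(K).$$

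The fibres are connected, so $\theta_r-\theta_{r'}$ is constant on each fibre over $V_r\cap V_{r'}$. Hence $Ge^{-\mathrm i\theta}$ is constant on every fibre. It therefore equals $g\circ\mathrm{pr}_0$ for a continuous $g:\mathbb D\to\mathbb T$.

Over $\partial\mathbb D$, the map $\mathrm{pr}_0$ is a homeomorphism and coincides with $G$. So $g|_{\partial\mathbb D}$ has degree one. This is impossible, because $g$ is continuous on the whole disc. ∎

The weak topology is finer than the pointwise topology, so part (2) of Theorem B follows.

### 3.3. Two approximation lemmas

**Lemma 3.3.** *Let $S\subset H\times\omega_1^k$ be active at $\delta$. Let $s^*=(t,\beta_1,\dots,\beta_k)$, where the $\beta_i\ge\delta$ are distinct, and suppose that $J_0(s^*)\in\overline{J_0(S)}$. Then for all folds $\rho_1,\dots,\rho_k$ and all $\gamma\in[\delta,\omega_1]$,*

$$y_\gamma:=(t,\ j_{\beta_1}^\gamma\circ\rho_1,\ \dots,\ j_{\beta_k}^\gamma\circ\rho_k)\in\overline{J_\gamma(S)}.$$

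*Proof.* By density we may assume that all $\rho_i\in\mathcal R$. We use induction on $\gamma$.

For $\gamma=\delta$, the map $j^\delta_{\beta_i}\circ\rho_i$ is constant, and its value is the only point of $K_\delta$ over $b_{\beta_i}$. Since $\mathrm{pr}_0$ is closed, each neighbourhood of that point contains all fibres over points near $b_{\beta_i}$. So the assertion follows from $J_0(s^*)\in\overline{J_0(S)}$.

If $\gamma>\delta$ is a limit, every neighbourhood of $y_\gamma$ contains the preimage of a neighbourhood of $y_\beta$ for some $\beta\in[\delta,\gamma)$. The induction hypothesis then applies.

Now let $\gamma=\beta+1>\delta$. Suppose first that $\beta\notin\{\beta_1,\dots,\beta_k\}$. Choose $s_n\in S$ with $J_\beta(s_n)\to y_\beta$. The ranges of all the maps involved avoid $x_\beta$, and composition with $u_\beta$ is continuous on $C(\mathbb T,K_\beta\setminus\{x_\beta\})$. By (5), $J_{\beta+1}(s_n)\to y_{\beta+1}$.

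Suppose next that $\beta=\beta_i$. Let $(U_n)$ be a decreasing local base at $y_\beta$, taken from the fixed base of $E_\beta^k$. We have $y_\beta\in\overline{J_\beta(S)}$, and the $i$-th map of $y_\beta$ is the constant $x_\beta$. So each $(S,i,U_n,\rho_i)$ is a requirement at $\beta$. By (R2), there are $s_n\in S$ with $J_\beta(s_n)\to y_\beta$ and $u_\beta\circ j^\beta_{\alpha_i(s_n)}=\rho_i$. By (5),

$$j^{\beta+1}_{\alpha_i(s_n)}=(j^\beta_{\alpha_i(s_n)},\rho_i)\longrightarrow(x_\beta,\rho_i)=j_\beta^{\beta+1}\circ\rho_i.$$

The other coordinates converge as in the first case. ∎

**Lemma 3.4.** *Let $\delta<\omega_1$, and let $\sigma\in M(K)$ vanish on $\Gamma_\alpha$ for every $\alpha\ge\delta$. If a net $(\sigma_\iota)$ in $M(K)$ satisfies $(\mathrm{pr}_\delta)_*\sigma_\iota\to(\mathrm{pr}_\delta)_*\sigma$, then $\sigma_\iota\to\sigma$.*

*Proof.* By compactness of $M(K)$, it suffices to show that any $\sigma'\in M(K)$ with the same image on $K_\delta$ as $\sigma$ equals $\sigma$.

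Let $\delta\le\gamma<\omega_1$, and let $N\subset K_\delta$ be the countable set of points over the $b_\alpha$ with $\delta\le\alpha<\gamma$. The set $\mathrm{pr}_\delta^{-1}(N)\subset K$ is null for $\sigma$, and hence for $\sigma'$. Over $K_\delta\setminus N$, the closed map $K_\gamma\to K_\delta$ is one-to-one, so it has a continuous inverse there.

Thus each $f\in C(K)$ that factors through $K_\gamma$ agrees, off $\mathrm{pr}_\delta^{-1}(N)$, with $h\circ\mathrm{pr}_\delta$ for a bounded Borel function $h$ on $K_\delta$. So $\sigma(f)=\sigma'(f)$. As $\gamma$ varies, these functions are dense in $C(K)$ by the Stone–Weierstrass theorem. ∎

### 3.4. The weak topology

**Proposition 3.5.** *$C(K)$ is hereditarily Lindelöf in the weak topology.*

*Proof.* Suppose not. Then there are functions $f_\xi\in C(K)$, $\xi<\omega_1$, such that each $f_\xi$ has a weak neighbourhood containing no $f_\eta$ with $\eta>\xi$.

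The measures in $M(K)$ generate the weak topology. Pass to an uncountable subsequence and rescale so that $\|f_\xi\|\le1$. We may then assume that there are $m\ge1$, $\varepsilon>0$ and $\mu_\xi^1,\dots,\mu_\xi^m\in M(K)$ with

$$\max_{l\le m}|\mu_\xi^l(f_\eta-f_\xi)|\ge4\varepsilon\qquad(\xi<\eta).$$

For each $\xi$, only countably many of the disjoint circles $\Gamma_\alpha$ have positive measure for some $\mu_\xi^l$. Choose a finite set $a_\xi\subset\omega_1$ containing $\xi$ such that $\sum_{\alpha\notin a_\xi}\mu_\xi^l(\Gamma_\alpha)<\varepsilon$ for all $l$. Subtract from $\mu_\xi^l$ its restrictions to the circles $\Gamma_\alpha$ with $\alpha\notin a_\xi$. The displayed inequality then still holds with $2\varepsilon$ in place of $4\varepsilon$, and now $\mu_\xi^l(\Gamma_\alpha)=0$ for $\alpha\notin a_\xi$.

Passing to an uncountable subsequence again, we may assume that $|\mu_\xi^l(f_\xi)-\mu_\eta^l(f_\eta)|\le\varepsilon$ for all $\xi,\eta,l$. Hence

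$$\max_{l\le m}|\mu_\xi^l(f_\eta)-\mu_\eta^l(f_\eta)|\ge\varepsilon\qquad(\xi<\eta).\tag{6}$$

By the Δ-system lemma, we may also assume that there are $\delta_0<\omega_1$ and $k\ge1$ for which the sets

$$a_\xi\setminus\delta_0=\{\alpha(\xi,1),\dots,\alpha(\xi,k)\}$$

are pairwise disjoint and have $k$ elements. Write

$$\mu_\xi^l=\sigma_\xi^l+\sum_{i=1}^k(j_{\alpha(\xi,i)})_*\nu_\xi^{l,i},$$

where $\nu_\xi^{l,i}\in M(\mathbb T)$, and $\sigma_\xi^l\in M(K)$ vanishes on $\Gamma_\alpha$ for all $\alpha\ge\delta_0$.

Embed the compact metrizable space $M(K_{\delta_0})^m\times M(\mathbb T)^{mk}$ in $H$, and put

$$t_\xi=\Big(\big((\mathrm{pr}_{\delta_0})_*\sigma_\xi^l\big)_l,\ \big(\nu_\xi^{l,i}\big)_{l,i}\Big)\in H,\qquad s_\xi=(t_\xi,\alpha(\xi,1),\dots,\alpha(\xi,k)).$$

Choose a countable $I\subset\omega_1$ such that $\{J_0(s_\xi):\xi\in I\}$ is dense in $\{J_0(s_\xi):\xi<\omega_1\}$. The pattern $S=\{s_\xi:\xi\in I\}$ is active at some $\delta$. By disjointness, there is $\eta>\sup I$ with $\alpha(\eta,i)\ge\delta$ for all $i$.

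Put $f=f_\eta$ and $h_i=f\circ j_{\alpha(\eta,i)}$. Apply Lemma 3.1 to $h_i$ and $\sum_l\nu_\eta^{l,i}$ to obtain folds $\rho_i$ with

$$\int|h_i\circ\rho_i-h_i|\,d\nu_\eta^{l,i}<\frac{\varepsilon}{2k}\qquad\text{for all }l,i.\tag{7}$$

By Lemma 3.3, there is a net of indices $\xi\in I$ along which $t_\xi\to t_\eta$ and $j_{\alpha(\xi,i)}\to j_{\alpha(\eta,i)}\circ\rho_i$ uniformly for each $i$. Along this net:

* $\sigma_\xi^l\to\sigma_\eta^l$, by Lemma 3.4;
* $\nu_\xi^{l,i}\to\nu_\eta^{l,i}$;
* $f\circ j_{\alpha(\xi,i)}\to h_i\circ\rho_i$ uniformly.

Therefore, for every $l$,

$$\mu_\xi^l(f)\longrightarrow\sigma_\eta^l(f)+\sum_{i=1}^k\int h_i\circ\rho_i\,d\nu_\eta^{l,i}.$$

By (7), this limit is within $\varepsilon/2$ of $\mu_\eta^l(f)$. Since every $\xi\in I$ is less than $\eta$, this contradicts (6). ∎

This proves part (1) of Theorem B.

### 3.5. The remaining properties of $K$

The fibres of the closed map $\mathrm{pr}_0:K\to\mathbb D$ are connected metrizable $G_\delta$-sets. So $K$ is connected and its points are $G_\delta$-sets. Being compact, $K$ is first countable.

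If $K$ were not hereditarily separable, there would be points $v_\xi$, $\xi<\omega_1$, with $v_\xi\notin\overline{\{v_\zeta:\zeta<\xi\}}$. Choose $g_\xi\in C(K)$ equal to $1$ at $v_\xi$ and to $0$ at all earlier points. The neighbourhood $\{g:g(v_\xi)>0\}$ of $g_\xi$ then contains no later $g_\eta$. This contradicts Proposition 3.5.

Finally, let $\lambda=e^{2\pi\mathrm i/3}$, and consider the points

$$\big(j_\alpha(1),j_\alpha(\lambda),j_\alpha(\lambda^2)\big)\in K^3,\qquad\alpha<\omega_1.$$

The set of triples in $K^3$ whose image under $F_\alpha$ lies in no closed semicircle is open. It contains the $\alpha$-th of these points and, by (R1), none of the others. So these points form an uncountable discrete subspace of $K^3$. This completes the proof of Theorem B. ∎
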